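\documentclass[12pt,a4paper]{article}
\usepackage{amssymb,amsfonts,amsthm,amsmath,a4}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\QI}{\operatorname{QI}}
\newcommand{\Comm}{\operatorname{Comm}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\sep}{\operatorname{sep}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bpr}{\noindent \textbf{Proof}: }
\newcommand{\ep}{\hfill$\square$\medskip}

\title{Quasi-isometric rigidity of the Grigorchuk group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We classify the quasi-isometries of the first Grigorchuk group $G$:
each one lies at bounded distance from an isomorphism between two
subgroups of finite index. Hence the quasi-isometry group of $G$ is
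R\"over's finitely presented simple group. The classification is
uniform in the quasi-isometry constants, and implies that every
finitely generated group quasi-isometric to $G$ is isomorphic to $G$
up to finite index and finite kernel.

\medskip

\noindent {\sl Mathematics Subject Classification:} Primary 20F65;
Secondary 20E08, 20F69, 43A07.

\noindent {\sl Key words and Phrases:} quasi-isometric rigidity,
intermediate growth, amenability, self-similar groups, abstract
commensurator.
\end{abstract}

\noindent \textbf{Notation.} We write $|v|$ for the length of a binary
word $v$. A \textit{ray} is an infinite binary word $x$, and $x_k$ is
its prefix of length $k$. For distinct rays, $\sep(x,y)$ is the least
$k$ with $x_k\neq y_k$. Paths in graphs are piecewise linear, and
$|\gamma|$ is the length of the path $\gamma$.

\section{Introduction}

A basic problem about an amenable group is to find all the finitely
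generated groups quasi-isometric to it. Cornulier, Tessera and Valette
\cite{CTV} showed that for $\Z^n$ the answer can be read off from the
growth of cocycles. They average a quasi-isometry with an invariant
mean, obtain a cocycle of linear growth, and conclude with Shalom's
Property $H_{FD}$ \cite{Sha}. An infinite, finitely generated amenable
group with this property virtually maps onto $\Z$, so the method says
nothing about torsion groups.

The other known rigid families of amenable groups are also close to
being solvable. They include nilpotent groups \cite{Gro}, solvable
Baumslag--Solitar groups \cite{FM}, lattices in Sol and lamplighter
groups \cite{EFW} and, by a recent preprint, all polycyclic groups
\cite{OAI}. As far as we know, there has been no rigidity theorem for
a group of intermediate growth.

We prove one for the first Grigorchuk group $G$, the original example
of such a group \cite{Gri}. Call \textit{commensuration} of $G$ an
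isomorphism between two subgroups of finite index.

\begin{Thm}[\textnormal{see \S\ref{subs:proofs}}]\label{main}
For every $L\ge1$ there are $D\ge 0$ and a finite set $E$ of
commensurations of $G$ with the following property. If $f:G\to G$ is
an $(L,L)$-quasi-isometry, there is $\alpha\in E$ such that
$d(f(g),f(1)\alpha(g))\le D$ for all $g$ in the domain of $\alpha$.
\end{Thm}

\begin{Thm}[\textnormal{see \S\ref{subs:proofs}}]\label{rigid}
Let $\Gamma$ be a finitely generated group quasi-isometric to $G$.
Then some finite index subgroup of $\Gamma$ has a homomorphism to $G$
with finite kernel and image of finite index.
\end{Thm}

In particular, $\Gamma$ is a torsion group. Theorem \ref{main} has no
analogue for $\Z^n$, Sol or the lamplighter groups, which have
uncountably many quasi-isometries up to bounded distance.

Let $\QI(G)$ be the group of quasi-isometries of $G$ modulo bounded
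distance, and let $\Comm(G)$ be the group of commensurations modulo
agreement on a finite index subgroup. R\"over \cite{Rov} proved that
$\Comm(G)$ is the finitely presented simple group generated by $G$ and
Thompson's group $V$.

\begin{Cor}\label{corQI}
The natural map $\Comm(G)\to\QI(G)$ is an isomorphism. Thus $\QI(G)$
is an infinite, finitely presented simple group.
\end{Cor}

\begin{Cor}\label{corbil}
The quasi-isometric groups $G$ and $G\times\Z/3\Z$ are not
bi-Lipschitz equivalent.
\end{Cor}

Here is an outline of the proof. We replace $G$ by a graph $X$, on
which taking the section at a word $v$ becomes a folding map
$p_v:X\to X$. This is the limit $G$-space of Nekrashevych \cite{Nek}.
In Section \ref{Sec:prod} we show that a quasi-isometry $f$ respects
the maps $p_v$, up to errors of the size of a few edges of the target.
The argument uses commuting loops. It rests on Lysenok's substitution
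\cite{Lys} and on the product structure of truncated presentations of
$G$, found by Grigorchuk and de la Harpe \cite{GH}. Truncated
presentations were applied to quasi-isometries of lamplighter groups
by Genevois and Tessera \cite{GT}.

Errors of this size still hide the graph structure, and Section
\ref{Sec:growth} removes them. In place of a Hilbert cocycle we use
the real functions $P_v$, which record how far $v$ has moved along its
Schreier graph. We study the linear growth rate of $P_v\circ f$.
Averaging with an invariant mean gives a large ball on which this
function is almost affine, with the largest possible slope. The idea
of differentiating where the slope is nearly maximal is classical (see
\cite{BJLPS}), and differentiation of quasi-isometries is due to
Eskin, Fisher and Whyte \cite{EFW}. On that ball the branching of $X$
forces the slope to be close to a power of $2$. Comparing with the
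inverse map, we find that the maximal slopes of $f$ and of its inverse
have product at most about $1$. This leaves no room for distortion
anywhere in $X$. We conclude in Section \ref{Sec:rigid}.

\medskip

We end with two questions that are not settled here.
\begin{itemize}
\item We do not prove the conjecture of \cite{CTV} that only virtually
abelian groups, among finitely generated groups, embed
quasi-isometrically into a Hilbert space.
\item We do not treat the other groups $G_\omega$ of \cite{Gri}. Our
proof uses both torsion and length estimates that are uniform over the
levels of the tree.
\end{itemize}

\section{Preliminaries}

\subsection{The group}

From now on $V=\{1,b,c,d\}$ is the Klein group, and
$\tilde G=\langle a\,|\,a^2\rangle*V$. This group acts on the right on
binary words, by $(vu)\cdot g=(v\cdot g)(u\cdot g|_v)$. The
\textit{sections} $g|_v\in\tilde G$ obey $(gh)|_v=g|_v\,h|_{v\cdot g}$
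and $g|_{vu}=(g|_v)|_u$. The letter $a$ exchanges $0$ and $1$ and has
trivial sections, while $V$ fixes $0$ and $1$, with
$$b|_0=a,\quad b|_1=c,\qquad c|_0=a,\quad c|_1=d,\qquad
d|_0=1,\quad d|_1=b.$$
Let $N$ be the kernel of the action. Then $G=\tilde G/N$. We use the
following standard facts; see \cite{Gri} and \cite[Chap.~VIII]{Har}.

\begin{enumerate}
\item[1)] $G$ is an infinite $2$-group of subexponential growth, hence
amenable. The element $ad$ has order $4$.
\item[2)] $G$ acts transitively on $\{0,1\}^k\times G$ by
$(u,h)\cdot g=(u\cdot g,h\,g|_u)$.
\item[3)] $G$ has a normal subgroup $K$ of finite index such that, for
$g\in K$ and any word $v$, the transformation $g_v$ acting as $g$
below $v$ and trivially elsewhere belongs to $G$. These elements form
a subgroup $K_v$, and $\prod_{|v|=k}K_v$ has finite index in $G$.
\item[4)] The endomorphism $\sigma$ of $\tilde G$ given by $a\mapsto
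aca$, $b\mapsto d$, $c\mapsto b$, $d\mapsto c$ maps $N$ into $N$.
\end{enumerate}

\subsection{The graph and its foldings}

Let $X$ be the quotient of $G\times[0,1]$ by $(g,0)\sim(gs,0)$ for
$s\in V$ and $(g,1)\sim(ga,1)$. It is a connected graph whose edges
have length $1$ and are indexed by $G$. The vertices $(g,0)$ have
degree $4$, and we call them \textit{branch vertices}. The others have
degree $2$. The left action of $G$ is proper and cocompact. Set
$o=(1,0)$ and $\tau(g,t)=t$. For $i=0,1$, define
$$p_i(g,t)=\begin{cases}(g|_i,\;t/2)&\text{if }i\cdot g=1,\\
(g|_i,\;1-t/2)&\text{if }i\cdot g=0.\end{cases}$$
The formulas for the sections show that $p_i:X\to X$ is well defined,
continuous and open. Define $p_v$ for all words by
$p_{vu}=p_u\circ p_v$. Then
\begin{equation}\label{equiv}
p_v(gz)=g|_v\,p_{v\cdot g}(z).
\end{equation}

The map $p_v$ sends the edge $g$ affinely onto $\{g|_v\}\times
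I_{v\cdot g}$. Here $u\mapsto I_u$ is a bijection from $\{0,1\}^{|v|}$
to the dyadic subintervals of $[0,1]$ of length $2^{-|v|}$. Paths lift
through $p_v$ from any preimage of their origin, and lifting
multiplies length by $2^{|v|}$. By 2) and openness, $p_v$ is onto and
its fibres are the orbits of
$$R_v=\{g\in G:\;v\cdot g=v,\;g|_v=1\}.$$

The function $P_v=2^{|v|}\,\tau\circ p_v$ is $1$-Lipschitz, and the
definitions give
\begin{equation}\label{tent}
P_v=\dist(P_{vu},2^{|v|+1}\Z),\qquad
\tau p_{v0}+\tau p_{v1}=1.
\end{equation}

For a path $\gamma$, let $\ell_v(\gamma)$ be $2^{|v|}$ times the
length of the reduced path homotopic to $p_v\gamma$ with fixed ends.
It is subadditive under concatenation, and
$\ell_{vu}(\gamma)\le\ell_v(\gamma)\le|\gamma|$. It bounds the
difference of the values of $P_v$ at the ends of $\gamma$. We call
$\gamma$ \textit{$v$-straight} if $p_v\gamma$ is reduced. By lifting,
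a $v$-straight path extends $v$-straightly in both directions.

\begin{Lem}\label{periodic}
A $u$-straight path $\beta$ is contained in a periodic $u$-straight
path, whose period is bounded in terms of $|u|$ and $|\beta|$.
\end{Lem}

\bpr Extend $\beta$ until $p_u$ maps both of its ends to branch
vertices. Such an end is a point $(g,0)$ with $u\cdot g=1^{|u|}$. Its
stabilizer $gVg^{-1}$ fixes $u$, and $p_u$ is injective near it. Take
non-trivial elements $s_1,s_2$ fixing the origin and the end of
$\beta$. By (\ref{equiv}), the concatenation of $\beta$,
$s_2\beta^{-1}$, $s_2s_1\beta,\dots$ is $u$-straight. It is periodic
because $s_2s_1$ has finite order. For given $|u|$ and bounded
$|\beta|$, only finitely many extended paths occur up to translation,
which bounds the period.\ep

\subsection{Loops}

Reading the letters at successive vertices identifies $\pi_1(X,z)$
with $N$, for $z$ inside an edge $g$. The map induced by $p_v$ is
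$(p_v)_*:r\mapsto r|_{v\cdot g}$. Let $M\subset N$ be the normal
closure of $(ad)^4$ in $\tilde G$. The sections of its elements at
non-empty words are trivial in $\tilde G$. Set
$$N_n=\{r\in N:\;r|_v\in M\text{ for all }v\in\{0,1\}^n\}.$$
These subgroups increase with $n$ and are normal in $\tilde G$, so
membership of a loop in $N_n$ does not depend on the base point. The
next lemma is proved in the appendix.

\begin{Lem}\label{loops}
There is $C_0\ge1$ such that the following hold for all $n$, all $v$
of length $n$ and all midpoints $z$ of edges.
\begin{itemize}
\item[(1)] As a normal subgroup of $\pi_1(X)$, $N_n$ is generated by
free loops of length at most $C_02^n$.
\item[(2)] Every loop of length $l$ at $p_v(z)$ is homotopic to the
image of a loop at $z$ of length at most $C_02^n(l+1)$.
\item[(3)] The maps $(p_u)_*$, $|u|=n$, identify $\pi_1(X,z)/N_n$ with
a direct product $\prod_u\Pi_u$ of copies of $N/M$. The image of
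$\ker(p_v)_*$ is $\prod_{u\neq v}\Pi_u$. The components of a loop of
length $l$ are represented by loops of length at most $C_0(l+2^n)$.
\item[(4)] Let $\gamma$ join $z$ to a midpoint $z'$, with
$\ell_v(\gamma)=0$. If an element of $\Pi_v$ is represented by a loop
at $z$, then its transport along $\gamma$ is represented by a loop of
the same length at $z'$.
\end{itemize}
\end{Lem}

\section{Quasi-isometries respect the sections}\label{Sec:prod}

After a bounded perturbation and a change of $L\ge 1$, a
quasi-isometry of $G$ and its quasi-inverse become piecewise linear
$L$-Lipschitz maps $f,\bar f:X\to X$, with $f\bar f$ and $\bar ff$
within distance $L$ of the identity. We fix such maps. \textit{All
constants below depend only on $L$}, unless we say otherwise, and
everything applies with $f$ and $\bar f$ exchanged.

Fix $m\ge2$ with $2^m\ge 2C_0L$. If $|w|\ge m$, then $p_wf\bar f$ is
within distance $1/2$ of $p_w$, so the two maps are homotopic along
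geodesics.

\begin{Def}
A word $v$ \textit{controls} $w$ (for $f$) if $|v|=|w|-m$ and
$\ker(p_v)_*\subset\ker(p_wf)_*$.
\end{Def}

\begin{Prop}\label{control}
Every word $w$ with $|w|\ge m$ is controlled by a unique word $v$.
There is a constant $C_1$ such that, for every path $\gamma$,
$$\ell_v(\gamma)=0\quad\Longrightarrow\quad
\ell_w(f\gamma)\le C_12^{|v|}.$$
\end{Prop}

\bpr Put $n=|w|-m$ and $\Phi=(p_wf)_*$. The loops of Lemma
\ref{loops}(1) have images of length at most $1$, so $\Phi$ factors
through $\prod_u\Pi_u$.

Let $z$ be any midpoint. Near $p_wf(z)$ there are two non-commuting
loops of bounded length. Lift them by Lemma \ref{loops}(2) to loops
near $f(z)$, apply $\bar f$, and join the result to $z$. This gives
two loops at $z$, of length $O(2^n)$, whose images under $\Phi$ do not
commute. Distinct factors $\Pi_u$ commute. Hence, for some $v$, the
components $\beta_1,\beta_2\in\Pi_v$ of these loops have non-commuting
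images. By Lemma \ref{loops}(3), they are represented by loops of
length $O(2^n)$ at $z$.

A non-abelian subgroup of the free group $\pi_1(X)$ has trivial
centralizer. So $\Phi(\Pi_u)=1$ for $u\ne v$. By Lemma \ref{loops}(3),
$v$ is the unique word controlling $w$. In particular it does not
depend on $z$.

Now let $\ell_v(\gamma)=0$. As $p_v$ is open, we may prolong $\gamma$
by at most $1$ at each end and assume that it joins midpoints $z,z'$.
Lift $p_wf\gamma$ to the universal covering tree of $X$. By Lemma
\ref{loops}(4), $\Phi(\beta_1)$ and $\Phi(\beta_2)$ move both ends of
this lift by at most some constant $l$. So the geodesic between these
ends lies in both axes, except for a length $l/2$ at each end. In a
free action on a tree, the axes of two non-commuting elements overlap
by at most the sum of their translation lengths. Thus
$\ell_w(f\gamma)\le 3l\,2^{|w|}$.\ep

\begin{Cor}\label{fibres}
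Suppose that $v$ controls a prefix of $w$.
\begin{itemize}
\item[(1)] If $p_v(z)=p_v(z')$, then
$|P_w(fz)-P_w(fz')|\le C_12^{|v|}$.
\item[(2)] If $p_v\gamma$ and $p_v\gamma'$ are homotopic with fixed
ends, then $|\ell_w(f\gamma)-\ell_w(f\gamma')|\le 2C_12^{|v|}$.
\end{itemize}
\end{Cor}

\bpr Since $(p_v)_*$ is onto, two points of a fibre are joined by a
path $\eta$ with $\ell_v(\eta)=0$. This gives (1). For (2), take such
a path $\eta$ from the origin of $\gamma$ to that of $\gamma'$. Then
$\eta'=\gamma^{-1}\eta\gamma'$ also has $\ell_v(\eta')=0$, and
$\gamma'$ is homotopic to $\eta^{-1}\gamma\eta'$.\ep

\begin{Cor}\label{rays}
There is a bijection $x\mapsto x'$ of the set of rays such that, for
all $k\ge m$, $x_{k-m}$ controls $x'_k$ for $f$, and $x'_{k-m}$
controls $x_k$ for $\bar f$. It satisfies
$|\sep(x',y')-\sep(x,y)|\le m$.
\end{Cor}

\bpr By Lemma \ref{loops}(3), a non-trivial homomorphism on
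$\pi_1(X)/N_n$ kills $\ker(p_v)_*$ for at most one $v$ of length $n$.
Apply this to $(p_wf)_*$. It shows that the words controlling the
prefixes of $w$ are prefixes of the word controlling $w$. So $f$
defines a map on rays, and so does $\bar f$.

Suppose that $v$ controls $w$ for $f$ and $u$ controls $v$ for
$\bar f$. Then $\ker(p_u)_*\subset\ker(p_wf\bar f)_*=\ker(p_w)_*$. By
the same uniqueness, $u$ is a prefix of $w$. By symmetry the two maps
on rays are mutually inverse. The last assertion holds because $x'_k$
determines $x_{k-m}$, and $x_k$ determines $x'_{k-m}$.\ep

\section{Growth of the position functions}\label{Sec:growth}

In this section we fix a ray $x$ and a large integer $k^*$, to be
chosen in \S\ref{subs:everywhere}. Put
$$P=P_{x_{k^*}},\qquad P'=P_{x'_{k^*}},\qquad F=P'\circ f,\qquad
\bar F=P\circ\bar f.$$
The growth rate of $F$ at scale $2^n$ is
$$\lambda_n=2^{-n}\sup\{|F(z)-F(z')|:\;d(z,z')\le 2^n\},$$
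and $\bar\lambda_n$ is that of $\bar F$. Both are non-increasing in
$n$ and at most $L$.

Fix $n_0$ with $2^{n_0}\ge4L^2$. For $n_0\le n\le k^*$ we have
$\lambda_n,\bar\lambda_n\ge 1/(2L)$. Indeed, apply $\bar f$ to a path
of length $2^n/L$ along which $P'$ is monotone. We get two points at
distance at most $2^n$ where $F$ differs by at least $2^n/L-2L$.

\subsection{A ball on which $F$ is almost affine}

\begin{Prop}\label{affine}
There is a constant $C_2$ with the following property. For every
$s\ge1$ there are $\delta>0$ and $\Psi\ge s+m$, depending only on $s$
and $L$, such that if $n_0\le n\le k^*-\Psi$ and
$\lambda_n-\lambda_{n+\Psi}\le\delta$, then
$$|F-\kappa\lambda_nP-t_0|\le C_22^n$$
on some ball of radius $2^{n+s-1}$, for some sign $\kappa$ and some
real $t_0$.
\end{Prop}

\bpr Write $\lambda=\lambda_n$, $q=n+s$ and $R=R_{x_q}$. Choose a
right invariant mean on the amenable group $R$, and let $F^\natural(z)$
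be the mean of $h\mapsto F(hz)$. By Corollary \ref{fibres}(1) this is
well defined, and $|F^\natural-F|\le C_12^q$. Being $R$-invariant,
$F^\natural$ equals $\phi\circ p_{x_q}$ for a function $\phi$ on $X$.

Take two points at distance at most $2^{n+\Psi}$ at which $F$ differs
by at least $(\lambda-2\delta)2^{n+\Psi}$. A geodesic between their
images under $p_{x_q}$ consists of at most $2^{\Psi-s}$ edges and two
parts of edges, and $\phi$ varies by at most $L2^q$ on each. So, if
$\delta$ is small and $\Psi$ is large in terms of $s$ and $\delta$,
there is an oriented edge $J$ along which $\phi$ increases by at least
$(\lambda-3\delta)2^q$.

Cut $J$ into $2^s$ equal intervals $I$. The increment of $\phi$ on
each is at most $\lambda2^n$, by the definition of $\lambda_n$. Hence
each of these increments is at least $\lambda2^n-3\delta2^q$.

Let $z_0$ be a preimage of the midpoint of $J$. By (\ref{tent}),
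$p_{x_n}(z_0)$ is a vertex. Join it by a geodesic to each vertex
$\zeta$ at distance at most $2^{s-1}$, and lift this geodesic to a
path from $z_0$ to a point $z_\zeta$. These lifts are made of segments
$\eta$ of length $2^n$, whose total number is bounded in terms of $s$.
The map $p_{x_q}$ sends each $\eta$ homeomorphically onto one of the
intervals $I$. Orient $\eta$ accordingly, with ends $\eta_-,\eta_+$.
The function
$$h\mapsto\lambda2^n-\big(F(h\eta_+)-F(h\eta_-)\big)$$
is non-negative on $R$, and its mean is at most $3\delta2^q$. If
$\delta$ is small in terms of $s$, the sum of all these functions is
at most $2^n$ at some $h\in R$.

The function $P$ is $R$-invariant. Over $J$ it is an affine function
of $p_{x_q}$, of slope $\kappa 2^q$ for some sign $\kappa$. Summing
along the lifts, we obtain
$$|F(hz_\zeta)-F(hz_0)-\kappa\lambda(P(hz_\zeta)-P(hz_0))|\le2^n$$
for all $\zeta$. Every point of $B(hz_0,2^{q-1})$ is within $2^n$ of
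the $p_{x_n}$-fibre of some $hz_\zeta$. On such a fibre $P$ is
constant and $F$ varies by at most $C_12^n$. So $C_2=1+C_1+2L$
works.\ep

\subsection{Similarities preserve the branching}

Put $C_3=4L(L+C_2)$. Let $n\ge n_0$, let $A\le k^*-n$ be a positive
integer, and let $1/(2L)\le\lambda\le2L$.

\begin{Def}
We call $f$ an \textit{$(A,\lambda)$-similarity at $z_0$} if
\begin{align*}
|F(z)-F(z')|&\le\lambda\, d(z,z')+C_32^n
&&\text{on }B(z_0,2^{n+4A}),\\
|\bar F(z)-\bar F(z')|&\le\lambda^{-1} d(z,z')+C_32^n
&&\text{on }B(f(z_0),2^{n+4A}).
\end{align*}
\end{Def}

\begin{Prop}\label{similar}
For every $0<\eps\le1/20$ there is $A>4m$, depending only on $\eps$
and $L$, with the following property. If $f$ is an
$(A,\lambda)$-similarity at $z_0$, then there is an integer $e$ with
$|e|\le m$ and $|2^{-e}\lambda-1|\le\eps$. Moreover, for every ray $y$
with $y_{n+A+m}=x_{n+A+m}$ and every $k$ with $|k-(n+2A)|\le2m$:
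\begin{itemize}
\item[(1)] $|\tau p_{y'_k}f-\tau p_{y_{k-e}}|\le\eps$ on
$B(z_0,2^{n+3A})$;
\item[(2)] if $\sep(x',y')=k$, then $\sep(x,y)\le k-e$.
\end{itemize}
\end{Prop}

\bpr The notation $o(\cdot)$ refers to $A\to\infty$, uniformly in all
data other than $L$. All paths below have length $O(2^k)$ and stay
within $O(2^k)$ of $B(z_0,2^{n+3A})$ or of its image. They therefore
lie in the balls of the definition when $A$ is large. Put $j=n+A$.
Then $y_j=x_j$ and $y'_j=x'_j$.

\medskip

\textit{Step 1: for such paths,}
\begin{equation}\label{upper}
\ell_{y'_k}(f\gamma)\le\lambda|\gamma|+o(2^k),\qquad
\ell_{y_k}(\bar f\gamma)\le\lambda^{-1}|\gamma|+o(2^k).
\end{equation}
Whenever $p_{x'_j}f\gamma$ crosses a whole edge, $F$ changes by $2^j$.
This uses a length at least $(2^j-C_32^n)/\lambda$ of $\gamma$.
Counting crossings gives
$$\ell_{y'_k}(f\gamma)\le\ell_{x'_j}(f\gamma)\le
\frac{\lambda|\gamma|}{1-C_32^{-A}}+2^{j+1},$$
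which is the first inequality. The second is symmetric.

\medskip

\textit{Step 2: if $\gamma$ is $y_{k+m}$-straight and
$|\gamma|\le2^{k+m+1}$, then}
\begin{equation}\label{nofold}
\ell_{y'_k}(f\gamma)=\lambda|\gamma|+o(2^k).
\end{equation}
Let $\Delta=\lambda|\gamma|-\ell_{y'_k}(f\gamma)$. We repeat this loss
many times along one straight path. Fix integers $i\ge m$ and $T\ge1$,
independent of $A$, and write $y_{k+m}=y_{k-i}u$. Apply Lemma
\ref{periodic} to the $u$-straight path $p_{y_{k-i}}\gamma$, and lift
the result from the origin of $\gamma$. We get a $y_{k+m}$-straight
path $\omega$ containing $T$ disjoint subpaths which have the same
image as $\gamma$ under $p_{y_{k-i}}$. The ratio $|\omega|/2^k$ is
bounded in terms of $i$, $T$ and $L$. Use Corollary \ref{fibres}(2) on
these subpaths, and (\ref{upper}) on the rest of $\omega$:
$$\ell_{y'_k}(f\omega)\le
\lambda|\omega|-T(\Delta-2C_12^{k-i})+o(2^k).$$

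Next, reduce $p_{y'_k}f\omega$, and lift the reduced path to a path
$\omega'$ with the same origin as $f\omega$. Then
$|\omega'|=\ell_{y'_k}(f\omega)$. Since $y'_k$ controls $y_{k+m}$ for
$\bar f$, Corollary \ref{fibres}(2) and (\ref{upper}) give
$$|\omega|-2L\le\ell_{y_{k+m}}(\bar ff\omega)\le
\ell_{y_{k+m}}(\bar f\omega')+2C_12^k\le
\lambda^{-1}\ell_{y'_k}(f\omega)+2C_12^k+o(2^k).$$
Together these yield $2^{-k}\Delta\le 2C_12^{-i}+4LC_1/T+o(1)$. As $i$
and $T$ are arbitrary, (\ref{nofold}) follows.

\medskip

\textit{Step 3: if $p_{y_{k+m}}(\zeta)$ is a branch vertex, then
$p_{y'_k}f(\zeta)$ is within $o(1)$ of a branch vertex.}

Take three paths of length $2^k$ issuing from $\zeta$, any two of
which form a $y_{k+m}$-straight path. Lift their images under
$p_{y'_k}f$ to the universal covering tree, with a common origin. By
(\ref{nofold}), their ends are at distance $\lambda+o(1)$ from the
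origin and $2\lambda+o(1)$ from each other. So the three ends span a
non-degenerate tripod, whose centre is within $o(1)$ of the origin.

\medskip

\textit{Step 4: conclusion.} Let $z\in B(z_0,2^{n+3A})$ and
$t=P_{y_{k+m}}(z)$. There is a $y_{k+m}$-straight path of length
$2^{k+m+1}$, between two points as in Step 3, which reaches $z$ after
a length $t$. Along a reduced path starting at a branch vertex, the
value of $\tau$ after a length $l$ is $\dist(l,2\Z)$. So Steps 2 and 3
give
\begin{equation}\label{match}
\tau p_{y'_k}f(z)=\dist(2^{-k}\lambda t,2\Z)+o(1).
\end{equation}
At the far end of the path, the same argument shows that $2^m\lambda$
is within $o(1)$ of an integer. Exchanging $f$ and $\bar f$, and
taking $y=x$, so is $2^m/\lambda$. For large $A$ these two integers
have product $4^m$. Hence $\lambda=2^e+o(1)$ with $|e|\le m$. By
(\ref{tent}), $\tau p_{y_{k-e}}(z)=\dist(2^{e-k}t,2\Z)$, so
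(\ref{match}) gives (1).

For (2), suppose that $\sep(x',y')=k$ but $x_{k-e}=y_{k-e}$. Choose
$z\in B(z_0,2^{n+3A})$ with $\tau p_{x_{k-e}}(z)=0$. By (1), both
$\tau p_{x'_k}f(z)$ and $\tau p_{y'_k}f(z)$ are at most $\eps$. But
their sum is $1$, by (\ref{tent}).\ep

\subsection{From one ball to all balls}\label{subs:everywhere}

Let $A_0$ be given by Proposition \ref{similar} for $\eps=1/20$.

\begin{Prop}\label{everywhere}
One can choose $k^*$, depending only on $L$, so that for every ray $x$
there is $n\in[n_0,k^*-4A_0]$ for which $f$ is an
$(A_0,\lambda_n)$-similarity at every point of $X$.
\end{Prop}

\bpr Put $\eps_1=2^{-4A_0}/(12L)$, and let $A_1$ be given by
Proposition \ref{similar} for $\eps_1$. Choose $s\ge4A_0$ with
$2^{s-1}\ge 2L\,2^{4A_1}$, and take $\delta,\Psi$ from Proposition
\ref{affine}. Let $k^*=n_0+(\lceil2L/\delta\rceil+1)\Psi$. The
sequence $\lambda_n+\bar\lambda_n$ is non-increasing, with values in
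$[0,2L]$. So for some $n\in[n_0,k^*-\Psi]$ both
$\lambda_n-\lambda_{n+\Psi}$ and
$\bar\lambda_n-\bar\lambda_{n+\Psi}$ are at most $\delta$. Write
$\lambda=\lambda_n$ and $\bar\lambda=\bar\lambda_n$.

We claim that $f$ is an $(A_1,\lambda)$-similarity at the centre $z_0$
of the ball of Proposition \ref{affine}. The inequality for $F$ holds
because $P$ is $1$-Lipschitz. If $z,z'\in B(f(z_0),2^{n+4A_1})$, then
$\bar fz$ and $\bar fz'$ lie in that ball, so
$$\lambda|\bar F(z)-\bar F(z')|\le
|P'(f\bar fz)-P'(f\bar fz')|+2C_22^n\le d(z,z')+2L+2C_22^n.$$
This is the inequality for $\bar F$. In the same way, $\bar f$ is an
$(A_1,\bar\lambda)$-similarity at some point, for the ray $x'$. Let
$e$ and $\bar e$ be the two integers given by Proposition
\ref{similar}.

The two balls may be far apart, but conclusion (2) of Proposition
\ref{similar} does not refer to their location. Take a ray $y$ with
$\sep(x,y)=n+2A_1$. By Corollary \ref{rays}, that conclusion applies
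to both maps:
$$\sep(x,y)\le\sep(x',y')-e,\qquad\sep(x',y')\le\sep(x,y)-\bar e.$$
Hence $e+\bar e\le0$, and $\lambda\bar\lambda\le1+3\eps_1$.

By the definition of the growth rates, all $z,z'\in X$ satisfy
$$|F(z)-F(z')|\le\lambda\,d(z,z')+L2^n,\qquad
|\bar F(z)-\bar F(z')|\le\bar\lambda\,d(z,z')+L2^n.$$
If $d(z,z')\le2^{n+4A_0+1}$, then $\bar\lambda\,d(z,z')\le
\lambda^{-1}d(z,z')+2^n$, by the choice of $\eps_1$. This proves the
proposition.\ep

\section{Rigidity}\label{Sec:rigid}

\subsection{Deep sections are translations}

\begin{Prop}\label{translation}
There is a constant $C_4$ such that, for every ray $x$, there are
prefixes $v$ of $x$ and $w$ of $x'$, of lengths at most $k^*$, and an
element $h\in G$ with
$$d(p_wf(z),h\,p_v(z))\le C_4\qquad\text{for all }z\in X.$$
Moreover, $y\mapsto y'$ maps the rays starting with $v$ onto the rays
starting with $w$.
\end{Prop}

\bpr Take $n$ from Proposition \ref{everywhere}. The conclusions of
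Proposition \ref{similar} then hold on all of $X$, with $\eps=1/20$
and a single integer $e$. Put $k=n+2A_0$, $v=x_{k-e}$ and $w=x'_k$.

For $t\in\{0,1\}^3$, choose a ray $y$ starting with $vt$. Then $y'$
starts with $w$. Otherwise $k-2m\le\sep(x',y')\le k$, and Proposition
\ref{similar}(2) would give $\sep(x,y)\le k-e$. Write $y'_{k+3}=wt'$.

Call $z$ \textit{central} if $\tau p_v(z)=1/2$. Then $p_v(z)$ is the
midpoint of an edge $g(z)$, and $p_wf(z)$ is interior to an edge
$g'(z)$. The number $\tau p_{vt}(z)$ is the midpoint of
$I_{t\cdot g(z)}$, an interval of length $1/8$. The number
$\tau p_{wt'}f(z)$ lies in $I_{t'\cdot g'(z)}$. They differ by at most
$1/20$, so
\begin{equation}\label{labels}
t\cdot g(z)=t'\cdot g'(z)\qquad\text{for all }t\in\{0,1\}^3.
\end{equation}

Let $z_1,z_2$ be consecutive central points on an edge path. Between
them, $\tau p_v$ stays on one side of $1/2$. If it stays below, then
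$\tau p_wf$ avoids $1$; if it stays above, then $\tau p_wf$ avoids
$0$. So $g(z_2)=g(z_1)s$ and $g'(z_2)=g'(z_1)s'$, where $s,s'$ are
both in $V$ or both in $\langle a\rangle$. These two groups act
faithfully on $\{0,1\}^3$, so (\ref{labels}) gives $s=s'$. Therefore
$h=g'(z)g(z)^{-1}$ is the same for all central points. Every point is
within $2^{|v|}$ of a central point, so $C_4=2^mL+2$ works.

For any word $t$, (\ref{equiv}) shows that $p_{wt}f$ is within
$2^{-|t|}C_4$ of $h|_t\,p_{v(t\cdot h)}$. For long $t$ these maps are
homotopic, so $wt$ is controlled by a prefix of $v(t\cdot h)$. This
gives the last assertion.\ep

\subsection{Proofs of the main results}\label{subs:proofs}

\noindent\textbf{Proof of Theorem \ref{main}.} After a left
translation we may assume that the quasi-isometry fixes $1$, and
extend it to $X$ so that $f(o)=o$. Among the words $w$ of Proposition
\ref{translation}, keep those that are minimal for the prefix order.
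We get finitely many triples $(v_i,w_i,h_i)$ such that each ray starts
with exactly one $w_i$. By the last assertion of that proposition,
each ray also starts with exactly one $v_i$.

Taking $z=o$ shows that the $h_i$ have bounded length. The words have
length at most $k^*$. So for given $L$ there are finitely many
possible families of triples. Each family defines a commensuration
$$\alpha:\prod_iK_{v_i}\to\prod_iK_{w_i},\qquad
\prod_i(g_i)_{v_i}\mapsto\prod_i(h_ig_ih_i^{-1})_{w_i}.$$

Let $g=\prod_i(g_i)_{v_i}$. By (\ref{equiv}) and Proposition
\ref{translation}, both $p_{w_i}f(go)$ and $p_{w_i}(\alpha(g)o)$ are
at bounded distance from $h_ig_io$. Let $\alpha(g)g'$ be an edge
containing $f(go)$. Then all sections of $g'$ at words of length $k^*$
have bounded length. An element of $G$ is determined by these sections
and by its action on $\{0,1\}^{k^*}$. So $g'$ lies in a finite set
depending only on $L$.\ep

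\noindent\textbf{Proof of Corollary \ref{corQI}.} Left translation by
$g$ is at bounded distance from conjugation by $g$, so Theorem
\ref{main} gives surjectivity. If a commensuration $\alpha$ is at
bounded distance from the identity, then $g^{-1}\alpha(g)$ takes
finitely many values. The subgroup fixed by $\alpha$ then has finite
index, which gives injectivity.\ep

Note that $G$ embeds into $\QI(G)$ by left translations. Indeed, an
element $g\neq1$ moves some word $v$, and so commutes with no
non-trivial element of the infinite group $K_v$. Its centralizer
therefore has infinite index.

\medskip

\noindent\textbf{Proof of Theorem \ref{rigid}.} Let $q:\Gamma\to G$ be
a quasi-isometry with quasi-inverse $\bar q$. The maps $f_\gamma:
g\mapsto q(\gamma\,\bar q(g))$, $\gamma\in\Gamma$, are
quasi-isometries with common constants. Their classes define a
homomorphism $\rho:\Gamma\to\QI(G)$. By Theorem \ref{main},
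$\rho(\Gamma)$ lies in finitely many cosets of $G$, so
$\Gamma_0=\rho^{-1}(G)$ has finite index in $\Gamma$.

For $\gamma\in\Gamma_0$, the same theorem puts $\rho(\gamma)$ in
$f_\gamma(1)E_0$, where $E_0$ is the finite set of classes of elements
of $E$ that lie in $G$. So $\rho|_{\Gamma_0}$ is at bounded distance
from $q$. A homomorphism which is a quasi-isometry has finite kernel
and image of finite index.\ep

\noindent\textbf{Proof of Corollary \ref{corbil}.} A bi-Lipschitz
bijection $G\to G\times\Z/3\Z$, followed by the projection, would be a
quasi-isometry $f:G\to G$ all of whose fibres have three points. It is
at bounded distance from a commensuration $H\to H'$. Along a right
F\o lner sequence $(S_n)$, the ratio $|f^{-1}(S_n)|/|S_n|$ then tends
to $[G:H]/[G:H']$. This is a power of $2$ because $G$ is a $2$-group,
a contradiction.\ep

\appendix

\section{Short relators}

\noindent\textbf{Proof of Lemma \ref{loops}.} Up to an additive
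constant, the length of a reduced loop is twice the number of letters
$a$ in its word. The substitution $\sigma$ doubles this number.
Checking on generators, $\sigma(g)$ fixes $0$ and $1$, and
$$\sigma(g)|_1=g,\qquad\sigma(g)|_0\in\langle a,d\rangle.$$
Since $N\cap\langle a,d\rangle$ is generated by $(ad)^4$, we have
$\sigma(r)|_0\in M$ for $r\in N$.

\medskip

(1) Let $\tilde G^+$ be the subgroup of index $2$ fixing $0$ and $1$.
Then $N_1$ is the kernel of the section map
$\tilde G^+\to(\tilde G/M)^2$. The image projects onto each factor and
contains $(1,b)$ and $(b,1)$. So it contains $B\times B$, where $B$ is
the normal closure of $b$, of index $8$ in $\tilde G/M$. The image is
therefore finitely presented, and $N_1$ is the normal closure in
$\tilde G$ of a finite set.

We have $\sigma(N_n)\subset N_{n+1}$. If $r\in N_{n+1}$, then
$r|_0,r|_1\in N_n$, and comparing sections gives
$$r\equiv\sigma(r|_1)\;a\,\sigma(r|_0)\,a\pmod{N_1}.$$
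So $N_{n+1}$ is the normal closure of $N_1\cup\sigma(N_n)$. By
induction, $N_n$ is the normal closure in $\tilde G$ of words of
length $O(2^n)$. Their conjugates are free loops of length $O(2^n)$ in
$X$.

\medskip

(2) Let $|u|=n$. Lift through $p_u$ the segment of the edge $1$ that
joins the midpoints of $I_u$ and $I_{1^n}$. This gives $t\in\tilde G$
of length $O(2^n)$ with $u\cdot t=1^n$ and $t|_u=1$. For $r\in N$, put
$$r^{(u)}=t\,\sigma^n(r)\,t^{-1}\in N.$$
Its section at $u$ is $r$, and its other sections of level $n$ lie in
$M$. If $r$ has length $l$, then $r^{(u)}$ has length $O(2^n(l+1))$.
When $z$ lies in the edge $g$, the choice $u=v\cdot g$ proves (2).

\medskip

(3) By the definition of $N_n$, the sections embed $N/N_n$ into
$(N/M)^{2^n}$. The elements $r^{(u)}$ show that this embedding is
onto. If $r|_u\in M$, then $(r|_u)^{(u)}\in N_n$, and dividing $r$ by
this element makes its section at $u$ trivial. This identifies the
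image of $\ker(p_v)_*$. Finally, if $r$ has length $l$, then $r|_u$
has length $O(2^{-n}l+1)$. So the component $(r|_u)^{(u)}$ has length
$O(l+2^n)$.

\medskip

(4) Let $z$ lie in the edge $g$, put $u=v\cdot g$, and let
$h\in\tilde G$ be the word read along $\gamma$. The hypothesis means
that $u\cdot h=u$ and $h|_u=1$ in $\tilde G$. Let $r$ represent an
element of $\Pi_v$, so that its sections of level $n$ away from $u$
lie in $M$. Its transport $h^{-1}rh$ has the same sections as $r$
modulo $M$. So the word $r$, read from $z'$, represents the
transport.\ep

\end{document}
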